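\documentclass[11pt]{amsart}

\usepackage{palatino}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem} \rm}{\end{rem}}
\newtheorem{ques}[theorem]{Question}
\newenvironment{question}{\begin{ques} \rm}{\end{ques}}

\newcommand{\real}{\mathbb{R}}
\newcommand{\df}[1]{{\sc #1}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{OVERTWISTED GEODESIC BALLS FOR UNIT CURL EIGENFIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curl eigenfield of unit length on a Riemannian 3-manifold is
orthogonal to a contact structure. Etnyre, Komendarczyk and Massot
conjectured that this structure is \df{tight} on every embedded
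geodesic ball. We disprove the conjecture on every closed
\df{overtwisted} contact 3-manifold. An overtwisted ball can be
arbitrarily small compared with the injectivity radius at its center.
It can also have radius arbitrarily close to half the injectivity
radius of the manifold, and these examples show that the known
convexity estimate is optimal. We then prove that a ball whose radius
is one third of the injectivity radius of the manifold is always a
Darboux chart, with no assumption on curvature.
\end{abstract}

\maketitle

\section{Introduction}

Every contact form on a 3-manifold is a curl eigenform of unit length
for some Riemannian metric \cite{CH}. Such a metric is called
\df{compatible} with the contact structure. The dual vector field is
then a steady solution of the Euler equations \cite{EG}, and its
flowlines are geodesics. Etnyre, Komendarczyk and Massot
\cite{EKM12} discovered that a compatible metric controls the contact
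topology: geodesic balls are tight up to the convexity radius. This
estimate underlies their contact sphere theorem and its improvement by
Ge and Huang \cite{GH}. Later quantitative forms of the Darboux
theorem treat higher dimensions under curvature bounds \cite{EKM16},
and sub-Riemannian tubes about Reeb orbits \cite{ABBR}.

It was conjectured in \cite{EKM12} that convexity is not needed, that
is, that the following question has a positive answer.

\begin{question}\label{qe:main}
Let $g$ be a complete metric compatible with a contact structure $\xi$
on a 3-manifold. Is $\xi$ tight on every geodesic ball whose radius is
less than the injectivity radius at its center?
\end{question}

If the eigenform may have variable length, counterexamples exist on
the round sphere \cite{PS}. To our knowledge none was known for
compatible metrics.

We show that the answer is negative on every closed overtwisted
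contact 3-manifold. Write $\tau_p$ for the radius of the largest tight
embedded ball about $p$, and $\tau(g)$, $\inj(g)$ for the infima of
$\tau_p$, $\inj_p$ over the manifold. The ratio $\tau_p/\inj_p$ can be
arbitrarily small (Theorem \ref{th:pointed}). The weaker assertion
$\tau(g)=\inj(g)$ fails too: for each $\epsilon>0$ there is a
compatible metric with
\[
 \sec\le 1+\epsilon,\qquad \inj(g)\ge\pi-\epsilon,\qquad
 \tau(g)\le\frac{\pi}{2}+\epsilon
\]
(Theorem \ref{th:global}). Thus the estimate of \cite{EKM12} is
optimal. In the last section we show that the weaker assertion does
hold up to a universal factor: every compatible metric satisfies
$\tau(g)\ge\frac13\inj(g)$ (Theorem \ref{th:darboux}).

The counterexamples rest on an idea of Ghrist and Komendarczyk
\cite{GK}. They lift a function on a surface to an $S^1$-invariant
curl eigenform, make it overtwisted by prescribing the nodal set, and
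spend the remaining freedom, the length of the fibres, on making it
minimize energy. We let both the length and the twisting of the fibres
vary. This is enough freedom to keep the eigenform of unit length
while we prescribe the nodal set and the metric on the surface almost
independently.

All objects are smooth. Manifolds are connected and oriented, and
contact structures are positive and cooriented.


\section{Contact structures and compatible metrics}

A 1-form $\alpha$ on a 3-manifold $M$ is a \df{contact form} if
$\alpha\wedge d\alpha>0$. Its \df{Reeb field} $R$ is defined by
$\alpha(R)=1$ and $\iota_Rd\alpha=0$.

\begin{definition}
An \df{overtwisted disc} for $\xi=\ker\alpha$ is an embedded disc $D$
with $TD=\xi$ along $\partial D$. An open set is \df{overtwisted} if
it contains such a disc, and \df{tight} otherwise.
\end{definition}

By Bennequin's theorem \cite{Benn}, $(\real^3,\ker(dz+x\,dy))$ is
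tight.

\begin{definition}
A metric $g$ is \df{compatible} with $\xi$ if $\xi=\ker\alpha$ for a
form with $|\alpha|=1$ and $\ast d\alpha=\mu\alpha$, where $\mu>0$ is
constant. If $g$ is also complete, the \df{tightness radius} at $p$ is
\[
 \tau_p=\sup\{r\le\inj_p:\ \text{the open ball $B_p(r)$ is tight}\}.
\]
\end{definition}

Rescaling does not affect ratios of lengths, so we take $\mu=2$. The
compatible metrics are then exactly those of the form
\begin{equation}\label{eq:split}
 g=\alpha^2+h,
\end{equation}
where $\alpha$ is a contact form for $\xi$ and $h$ is a metric on
$\xi$ with area form $\frac12d\alpha$, extended by $h(R,\cdot)=0$. A
compatible metric given near a compact connected subset of $M$ thus
extends from that subset to $M$: extend $\alpha$ and $h$ by a
partition of unity, and normalize the area form of $h$. The field $R$
is dual to $\alpha$, and
$(\nabla_RR)^\flat=\iota_Rd\alpha+\frac12d|R|^2=0$. Hence Reeb orbits
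are geodesics of unit speed.

The following is the estimate with which we compare our results.

\begin{theorem}[Etnyre, Komendarczyk and Massot \cite{EKM12}]
\label{th:ekm}
For a complete compatible metric, $\tau(g)$ is at least the convexity
radius $\conv(g)$. In particular, if $\sec\le K$ with $K>0$, then
\[
 \tau(g)\ \ge\ \conv(g)\ \ge\
 \min\Bigl\{\frac{\inj(g)}{2},\frac{\pi}{2\sqrt K}\Bigr\}.
\]
\end{theorem}

To move examples from one manifold to another we use the flexibility
of overtwisted structures.

\begin{theorem}[Eliashberg \cite{Eli}; see {\cite[Corollary 1.4]{BEM}}]
\label{th:embed}
Let $(M,\xi)$ be an overtwisted contact 3-manifold, and let $V$ be
$\real^3$ or $\real^2\times S^1$ with any contact structure. Then every
compact subset of $V$ has a neighborhood which admits a contact
embedding into $(M,\xi)$.
\end{theorem}

The general statement requires a smooth embedding under which the two
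plane fields are homotopic. Here any orientation-preserving embedding
will do, since $V$ has the homotopy type of a point or a circle and
$S^2$ is simply connected.


\section{Eigenforms and geodesics}

We begin with the lift of \cite{GK}, adapted to eigenforms of unit
length. Let $\varphi\in\real/2\pi\mathbb Z$ be the coordinate on
$S^1$.

\begin{lemma}\label{th:lift}
Let $(\Sigma,g_\Sigma)$ be an oriented surface with area form
$\omega$. Let $f$ be a function on $\Sigma$ for which
$l=(f^2+\frac14|df|^2)^{1/2}$ is positive, and let $\eta$ be the sum
of $d\varphi$ and a 1-form on $\Sigma$. Give $\Sigma\times S^1$ the
metric $g=g_\Sigma+l^2\eta^2$ and the orientation $\omega\wedge\eta$.
Then
\[
 \alpha=f\eta-\frac{1}{2l}\ast_\Sigma df
\]
has unit length, and $\ast d\alpha=2\alpha$ if and only if
\begin{equation}\label{eq:twist}
 f\,d\eta=\frac{2f}{l}\,\omega+d\Bigl(\frac1{2l}\ast_\Sigma df\Bigr).
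\end{equation}
\end{lemma}

\begin{proof}
The first claim is the definition of $l$. For the second, compare
\[
 d\alpha=df\wedge\eta+f\,d\eta-d\Bigl(\frac1{2l}\ast_\Sigma df\Bigr),
 \qquad
 \ast\alpha=\frac fl\,\omega+\frac12\,df\wedge\eta .\qedhere
\]
\end{proof}

For a product metric, \eqref{eq:twist} is the eigenvalue equation for
$f$ used in \cite{GK}. We shall read it as an equation for $\eta$. It
then restricts $f$ and $g_\Sigma$ only along the nodal set.

Our examples live on $\real^3$, with cylindrical coordinates
$(t,\varphi,z)$ and origin $o$. They have the form
\begin{equation}\label{eq:model}
 \alpha=a(t)\,dz+f(t)\,d\varphi,\qquad g=dt^2+G_t,
\end{equation}
where $G_t$ is a metric with constant coefficients in $d\varphi$ and
$dz$. Near the axis $t=0$ they agree with the Hopf form and the metric
of the unit sphere,
\begin{equation}\label{eq:round}
 \alpha=\cos^2t\,dz+\sin^2t\,d\varphi,\qquad
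 g=dt^2+\cos^2t\,dz^2+\sin^2t\,d\varphi^2 .
\end{equation}
We call such a pair, with $|\alpha|=1$ and $\ast d\alpha=2\alpha$, a
\df{model}. A model is complete, since $t$ is the distance to the axis
and translations in $z$ act cocompactly on each set $\{t\le T\}$.

As in Giroux's criterion \cite{Giroux}, the nodal set of $f$ detects
overtwisting. Indeed, if $f(t_0)=0$ with $t_0>0$, then
$\{z=0,\ t\le t_0\}$ is an overtwisted disc in the closed ball of
radius $t_0$ about $o$. We call it the \df{nodal disc}.

To compute curvature it is convenient to describe \eqref{eq:model} by
the linear equation which $a$ and $f$ satisfy. A prime denotes the
derivative in $t$.

\begin{lemma}\label{th:geometry}
Let $A>0$ and $u$ be functions on an interval $I$, and put $b=A'/A$.
Let $a$ and $f$ be solutions of
\begin{equation}\label{eq:ode}
 y''=b\,y'-4u\,y
\end{equation}
with $af'-fa'=2A$. On $I\times\real^2$, where $\varphi$ is now a real
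coordinate, set
\[
 \alpha=a\,dz+f\,d\varphi,\qquad \beta=\tfrac12\alpha',\qquad
 G_t=\alpha^2+\beta^2,\qquad g=dt^2+G_t .
\]
\begin{itemize}
\item[(i)] We have $|\alpha|=1$ and $\ast d\alpha=2\alpha$.
\item[(ii)] The curvature operator of $g$ is the direct sum of the
scalar $(1-u)^2$ and the matrix
\[
 \begin{pmatrix}
  1+2u-3u^2 & u'+2bu\\
  u'+2bu & -A''/A-3+2u+u^2
 \end{pmatrix}.
\]
\item[(iii)] Suppose $0\le u\le1$. Let $\nu(t)$ be
$1+\max\{-b(t),0\}$, or $1/b(t)$ if $b(t)>1$. Then for $v\in\real^2$
and $t\le\bar t$,
\[
 |v|_{G_t}\le\exp\Bigl(\int_t^{\bar t}\nu\Bigr)\,|v|_{G_{\bar t}} .
\]
\item[(iv)] There is no nonconstant geodesic loop in
$I\times\real^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $dt\wedge\beta\wedge\alpha=A\,dt\wedge d\varphi\wedge dz$ and
$d\alpha=2\,dt\wedge\beta$, which gives (i).

By \eqref{eq:ode}, $\alpha'=2\beta$ and $\beta'=b\beta-2u\alpha$. The
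components $Y=(\alpha(v),\beta(v))$ of a constant vector
$v\in\real^2$ therefore satisfy $Y'=(S+\Omega)Y$, where
\[
 S=\begin{pmatrix}0&1-u\\1-u&b\end{pmatrix},\qquad
 \Omega=\begin{pmatrix}0&1+u\\-1-u&0\end{pmatrix}.
\]
The matrix $S$ represents $\frac12G_t'$, so it is the shape operator
of the level planes of $t$, and $\nabla_{\partial_t}v$ has components
$SY$. Hence $\nabla_{\partial_t}=d/dt-\Omega$ in this frame. Since $v$
is a Jacobi field along each $t$-line, the operator
$\mathrm{Rm}(\cdot,\partial_t)\partial_t$ equals
\[
 -(S'+S^2+S\Omega-\Omega S),
\]
which is the matrix in (ii). The level planes are flat and $S$ is
parallel along them. By the Gauss equation their tangent planes have
sectional curvature $-\det S=(1-u)^2$. By the Codazzi equation the
remaining entries of the curvature operator vanish. This proves (ii).

The least eigenvalue of $S$ is at least $-1-\max\{-b,0\}$. If $b>0$ it
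is also at least $-1/b$, because $\det S\ge-1$ and the other
eigenvalue is at least $b$. Thus $(\log|Y|)'\ge-\nu$, which gives
(iii).

Along a geodesic write $\theta=(\varphi,z)$. The covector
$P=G_t(\dot\theta,\cdot)$ is constant, by translation invariance. On a
loop, $0=\int P(\dot\theta)=\int|\dot\theta|^2$. So $\theta$ is
constant, and the geodesic is a $t$-line, which does not close up.
\end{proof}

We estimate injectivity radii by Klingenberg's lemma (see
\cite{Petersen}). If $g$ is complete and $\sec\le K$ with $K>0$, then
\begin{equation}\label{eq:kling}
 \inj_q\ge\min\bigl\{\pi/\sqrt K,\ \lambda_q/2\bigr\},
\end{equation}
where $\lambda_q$ is the infimum of the lengths of nonconstant
geodesic loops based at $q$. We also need a form of his long homotopy
lemma (compare \cite{AM}), whose short proof we include.

\begin{lemma}\label{th:homotopy}
Let $g$ be complete with $\sec\le K$, $K>0$, and let $\gamma$ be a
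nonconstant geodesic loop of length $\lambda$ in a subset
$C\subset M$. Suppose the inclusion of $C$ is homotopic to a constant
map through maps $F_\sigma:C\to M$ which multiply lengths of paths by
at most $\Lambda$. Then $\Lambda\lambda\ge2\pi/\sqrt K$.
\end{lemma}

\begin{proof}
Suppose not. The map $v\mapsto(q,\exp_qv)$, $v\in T_qM$, is a local
diffeomorphism from $\{v\in TM:|v|<\pi/\sqrt K\}$ to $M\times M$. By
the Gauss lemma, a path from $q$ of length less than $\pi/\sqrt K$
lifts to a path in this set starting at $0\in T_qM$.

Let $\gamma_1,\gamma_2$ be the two halves of $\gamma$, both running
from the base point to the midpoint. Let $v_i(\sigma)$ be the endpoint
of the lift of $F_\sigma\circ\gamma_i$. By homotopy lifting, $v_1$ and
$v_2$ are continuous. They lift the same path in $M\times M$, and they
agree when $F_\sigma$ is constant. Hence they always agree. For the
inclusion this says that $\gamma_1=\gamma_2$, which is impossible
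since they reach the midpoint with opposite velocities.
\end{proof}


\section{Overtwisted geodesic balls}

Geodesics issuing from the axis of a model are orthogonal to the
circles of rotation, so they see only the quotient surface. In the
first construction we keep the curvature of this surface at most one,
and move the nodal set toward the axis.

\begin{lemma}\label{th:model1}
For each $\epsilon\in(0,1)$ there is a model with $f(\epsilon)=0$ and
$\inj_o=\pi$.
\end{lemma}

\begin{proof}
Let $\chi$ be a nonincreasing function equal to $1$ on
$[0,\epsilon/4]$ and to $0$ on $[\epsilon/2,\infty)$. Define $w>0$ by
$w(0)=1$ and $w'=-\chi\sin t$. On $[0,\epsilon/2]$ we have
$w\ge\cos t$ and $w''\ge-\cos t$, so $w''\ge-w$ everywhere. Choose an
increasing function $\psi$ with
\[
 \psi(t)=t\quad(t\le\epsilon/4),\qquad
 \psi(t)=\pi+2(t-\epsilon)\quad(t\ge3\epsilon/4).
\]
Define $l>0$ and $k$ for $t>0$ by
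\begin{equation}\label{eq:lk}
 \frac{l'}{l}=(2-\psi')\cot\psi,\qquad
 k'=\frac{w(\psi'-2)-w'\cot\psi}{l},
\end{equation}
with $l=\sin t$ and $k=0$ for $t\le\epsilon/4$. Both right-hand sides
are read as zero for $t\ge3\epsilon/4$. They are smooth, since
$0<\psi<\pi$ on $(0,3\epsilon/4]$.

Put $f=l\sin\psi$. Then $f'=2l\cos\psi$, so $l^2=f^2+\frac14f'^2$. We
apply Lemma \ref{th:lift} to the half plane $t>0$ with
\[
 g_\Sigma=dt^2+w^2dz^2,\qquad \omega=w\,dz\wedge dt,\qquad
 \eta=d\varphi+k\,dz .
\]
Equation \eqref{eq:twist} becomes
$fk'=-2w\sin\psi-(w\cos\psi)'$, which holds by \eqref{eq:lk}. The form
$\alpha=f\eta+w\cos\psi\,dz$ and the metric $g$ agree with
\eqref{eq:round} for $t\le\epsilon/4$. We thus have a model, and
$f(\epsilon)=0$.

Let $\widehat\Sigma$ be the whole $(t,z)$-plane with the metric
$dt^2+w(|t|)^2dz^2$. Its curvature $-w''/w$ is at most $1$. It has no
geodesic loops, since $w^2\dot z$ is constant along geodesics. By
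\eqref{eq:kling} its injectivity radius is at least $\pi$. A unit speed
geodesic leaving the origin transversally to the line $t=0$ does not
return to this line before time $\pi$, since it would meet its mirror
image there.

Off the axis, the projection $(t,\varphi,z)\mapsto(t,z)$ is a
Riemannian submersion. Geodesics from $o$ are horizontal, because the
Killing field $\partial_\varphi$ vanishes at $o$. In cylindrical
coordinates $(\rho,\varphi,\zeta)$ on $T_o\real^3$, with $\rho>0$ and
$\rho^2+\zeta^2<\pi^2$, it follows that
\[
 \exp_o(\rho,\varphi,\zeta)=
 \bigl(t(\rho,\zeta),\ \varphi+\Theta(\rho,\zeta),\
 z(\rho,\zeta)\bigr).
\]
Here $(t,z)$ is the exponential map of $\widehat\Sigma$, and
$\Theta=-\int k\,dz$ along the corresponding geodesic. This is an
injective local diffeomorphism whose image misses the axis. The
vectors with $\rho=0$ are mapped injectively to the axis. Near the axis
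the curvature is identically $1$, so the first conjugate points along
it lie at distance $\pi$. Hence $\inj_o=\pi$.
\end{proof}

\begin{theorem}\label{th:pointed}
Let $(M,\xi)$ be a closed overtwisted contact 3-manifold, and let
$\epsilon>0$. There are a compatible metric and a point $p\in M$ with
$\inj_p=\pi$ and $\tau_p\le\epsilon$.
\end{theorem}

\begin{proof}
We may assume $\epsilon<1$. By Theorem \ref{th:embed}, a neighborhood
of the closed ball of radius $4$ about $o$ in the model of Lemma
\ref{th:model1} embeds in $(M,\xi)$. Extend the metric from this ball
to a compatible metric on $M$, and let $p$ be the image of $o$. Then
$\inj_p=\pi$, and the nodal disc gives $\tau_p\le\epsilon$.
\end{proof}

This answers Question \ref{qe:main}, but it gives no control of the
injectivity radius away from $p$. For that we use a different model. We
follow the round metric almost to $t=\pi/2$, where $\partial_z$ becomes
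very short. There a very small change in curvature reverses the sign of
$f'$. Strong negative curvature then drives $f$ to zero within a short
distance.

\begin{proposition}\label{th:model2}
Let $0<\delta<1/10$ and $r_\delta=e^{-5\delta}\pi/\sqrt{1+3\delta}$.
There is a model, given off the axis by Lemma \ref{th:geometry}, such
that:
\begin{itemize}
\item[(i)] $f$ has exactly one positive zero $t_0$, and
$t_0<\pi/2+3\delta$;
\item[(ii)] $u=0$ and $f'<0$ for $t\ge t_0$, and $A$ is affine with
positive slope for $t\ge7$;
\item[(iii)] $\sec\le1+3\delta$;
\item[(iv)] every nonconstant geodesic loop has length at least
$2r_\delta$.
\end{itemize}
\end{proposition}

\begin{proof}
The round pair \eqref{eq:round} corresponds to $A=\sin t\cos t$ and
$u=0$. We keep it on $[0,t_1]$, define $A$ and $u$ beyond $t_1$ in
three steps, and continue $a$ and $f$ by \eqref{eq:ode}. The identity
$af'-fa'=2A$ then persists. The parameters will satisfy
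\[
 \pi/2-\delta<t_1<t_2<\pi/2,\qquad t_3=t_2+\delta ,
\]
and $u$ will vanish outside $(t_2,t_3)$. On any interval where $u=0$,
the functions $a'/A$ and $f'/A$ are constant.

On $[t_1,t_2]$ let $A'=\chi\cos2t$, where the nonincreasing function
$\chi$ equals $1$ near $t_1$ and $0$ near $t_2$. Since $\cos2t<0$ here,
we have $A\ge\sin t\cos t$ and $A''\ge-2\sin2t\ge-4A$. Given $t_1$, we
take $t_2$ so close to it that $A(t_1)\le e^\delta A(t_2)$.

On $[t_2,t_3]$ let $A$ be constant and $u(t)=u_0(t-t_2)$. Here $u_0$ is
a fixed nonzero function supported in $(0,\delta)$, with
$0\le u_0\le\delta$ and $|u_0'|\le\delta$. The solution of
$y''=-4u_0y$ with $y(0)=1$, $y'(0)=0$ is positive on $[0,\delta]$ and
has $y'(\delta)<0$. As $t_1\to\pi/2$,
\[
 f(t_2)=2\int_0^{t_2}A\ \longrightarrow\ 1,\qquad
 f'(t_2)=2A(t_2)\ \longrightarrow\ 0 .
\]
We can therefore fix $t_1$ and $t_2$ so that $f>0$ on $(0,t_3]$ and
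$f'(t_3)<0$.

On $[t_3,t_3+\delta]$ let $b=A'/A$ increase smoothly from $0$ to a
constant $b_0$, and let $b=b_0$ on $[t_3+\delta,6]$. Then $A$ is convex
on $[t_3,6]$. Continue it as a convex function which is affine for
$t\ge7$. For $t\ge t_3$ we have $f'=-\kappa A$, with $\kappa>0$
independent of $b_0$. Choose $b_0\ge5/\delta$ so large that
\begin{equation}\label{eq:large}
 f(t)\le-e^\pi\qquad\text{for } t\ge t_3+2\delta .
\end{equation}
This gives (i) and (ii).

Outside $(t_2,t_3)$ we have $u=0$ and $A''\ge-4A$, so $\sec\le1$ by
Lemma \ref{th:geometry}(ii). On $(t_2,t_3)$ we have $b=0$. The diagonal
entries of the curvature operator are then at most $1+2\delta$, and the
off-diagonal entry is at most $\delta$ in absolute value. This proves
(iii).

For (iv), let $\gamma$ be a nonconstant geodesic loop of length
$\lambda<2\pi$, and let $t_-$ be the minimum of $t$ on $\gamma$. Then
$t<t_-+\pi$ on $\gamma$.

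Suppose that $t_-\ge t_3+2\delta$, and let $n$ be the winding number of
$\gamma$ about the axis. In this range $\nu\le1$. By Lemma
\ref{th:geometry}(iii) and \eqref{eq:large},
\[
 \lambda\ \ge\ e^{-\pi}\,|2\pi n\,\partial_\varphi|_{G_{t_-}}
 \ \ge\ 2\pi|n|\,e^{-\pi}|f(t_-)|\ \ge\ 2\pi|n| .
\]
So $n=0$, and $\gamma$ lifts to a loop with $\varphi$ real. This
contradicts Lemma \ref{th:geometry}(iv).

Hence $t_-<t_3+2\delta<2$, and $\gamma$ lies in $C=\{t\le6\}$. We have
\[
 \int_{t_1}^6\nu\ \le\ (t_3+\delta-t_1)+\log\frac{A(t_1)}{A(t_2)}
 +\frac5{b_0}\ \le\ 5\delta .
\]
Retract $C$ onto the round region $\{t\le t_1\}$ by the maps
\[
 (t,\varphi,z)\mapsto(\min\{t,\sigma\},\varphi,z),\qquad
 6\ge\sigma\ge t_1 .
\]
By Lemma \ref{th:geometry}(iii) they multiply lengths by at most
$e^{5\delta}$. Next scale $z$ linearly to $0$, and then scale $t$
linearly to $0$. By \eqref{eq:round} these two steps do not increase
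lengths. Lemma \ref{th:homotopy} now gives $\lambda\ge2r_\delta$.
\end{proof}

We next insert this model into a closed manifold, as a Lutz tube
\cite{Lutz} about a long closed Reeb orbit. The rest of the manifold is
enlarged until it is locally close to the Heisenberg group.

\begin{theorem}\label{th:global}
Let $(M,\xi)$ be a closed overtwisted contact 3-manifold, and let
$\epsilon>0$. There is a compatible metric $g$ with
\[
 \sec\le1+\epsilon,\qquad \inj(g)\ge\pi-\epsilon,\qquad
 \tau(g)\le\frac\pi2+\epsilon .
\]
\end{theorem}

\begin{proof}
Fix $\delta$ and the model of Proposition \ref{th:model2}. We construct
metrics $g_N$ on $M$ depending on a large parameter $N$.

\smallskip
\emph{The tube.} For $t\ge t_0$ the ratio $m=a'/f'$ is constant. Put
$\tilde\varphi=\varphi+mz$ and $\tilde a=a-mf$. Then
\[
 \alpha=\tilde a\,dz+f\,d\tilde\varphi,\qquad
 \tilde af'-f\tilde a'=2A .
\]
For $t\ge t_0$ the function $\tilde a$ is a constant $a_0$, and $a_0<0$
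since $f'<0$. Let $W_N$ be the quotient of the model by the isometry
\[
 (t,\tilde\varphi,z)\mapsto(t,\tilde\varphi,z+N/|a_0|),
\]
and let $\zeta=|a_0|z/N\in\real/\mathbb Z$.

The argument $\vartheta(t)$ of the complex number $N\tilde a/|a_0|+if$
has positive derivative for $t>0$. It starts at $0$, equals $\pi$ at
$t_0$, and tends to $3\pi/2$. Near $t=0$ it is a smooth function of
$t^2$ with positive derivative. So the radial coordinate
$\rho=\sqrt{\vartheta(t)}$ identifies $W_N$ with the contact solid
torus
\[
 V=\{\rho^2<3\pi/2\}\subset\real^2\times\real/\mathbb Z,\qquad
 \ker\bigl(\cos(\rho^2)\,d\zeta+\sin(\rho^2)\,d\tilde\varphi\bigr),
\]
which does not depend on $N$. On $\{\rho^2>\pi\}$ we use the coordinate
$y=\tan(\rho^2)=-f/N$. Write $V_c$ for the compact solid torus bounded
by $\{y=c\}$. By Theorem \ref{th:embed} we may regard $V_4$ as a subset
of $(M,\xi)$.

\smallskip
\emph{The metric.} For $t\ge7$ the function $f''$ is a negative
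constant, so $f'^2=-c_1f+c_2$ with constants $c_1>0$ and $c_2$. For
large $N$ the collar $1\le y\le4$ lies in this range. There
$\alpha=N\alpha_0$ and $g=N^2\alpha_0^2+Nh_N$, where
\[
 \alpha_0=-(d\zeta+y\,d\tilde\varphi),\qquad
 h_N=\frac{dy^2}{c_1y+c_2/N}+\frac{c_1y+c_2/N}{4}\,d\tilde\varphi^2 .
\]
Extend $\alpha_0$ from $\{1\le y\le3\}$ to a contact form for $\xi$ on
$M\setminus\operatorname{int}V_1$. Extend $h_N$ from the same set by
interpolating with a fixed metric on $\xi$, using a fixed cutoff, and
then normalizing the area form to $\frac12d\alpha_0$. The extended
$h_N$ converge smoothly to a metric $h_\infty$ on $\xi$.

Define $g_N$ to be the metric of $W_N$ on $V_3$, and
$N^2\alpha_0^2+Nh_N$ outside $V_1$. By \eqref{eq:split} it is
compatible with $\xi$. We claim that, for large $N$, it has
$\sec\le1+3\delta$ and no nonconstant geodesic loop shorter than
$2r_\delta$.

\smallskip
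\emph{Points of $V_2$.} The curvature bound is Proposition
\ref{th:model2}(iii). Since $f$ grows quadratically, $t=O(\sqrt N)$ on
$V_3$, and the distance from $V_2$ to $\partial V_3$ tends to infinity.
So a loop of length at most $2\pi$ based in $V_2$ stays in $V_3$. In
the model, $A\,dz=\frac12f'\alpha-f\beta$, whence $|dz|=O(1+t)$. The
integral of $dz$ over the loop is therefore $O(\sqrt N)$. It is also an
integer multiple of $N/|a_0|$, so it vanishes for large $N$. The loop
thus lifts to a loop in the model, and Proposition \ref{th:model2}(iv)
applies.

\smallskip
\emph{Points outside $V_2$.} Suppose the claim fails at points
$q_N\notin V_2$ for a sequence $N\to\infty$. We may assume $q_N\to q$.
Choose Darboux coordinates near $q$ with $\alpha_0=dZ+2X\,dY$. Each
$h_N$ is a quadratic form in $dX$ and $dY$. After a linear
area-preserving change of $(X,Y)$ and a corresponding change of $Z$, we
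have $h_\infty=dX^2+dY^2$ at $q$. If $q_N=(X_N,Y_N,Z_N)$, substitute
\[
 X=X_N+\frac t{\sqrt N},\qquad Y=Y_N+\frac\varphi{\sqrt N},\qquad
 Z=Z_N+\frac zN-\frac{2X_N\varphi}{\sqrt N}.
\]
Then $N\alpha_0=dz+2t\,d\varphi$, and $g_N$ converges smoothly on
compact subsets of $\real^3$ to the complete Heisenberg metric
\[
 dt^2+d\varphi^2+(dz+2t\,d\varphi)^2 .
\]
This is the case $I=\real$, $A=1$, $u=0$ of Lemma \ref{th:geometry}. It
has $\sec\le1$ and no nonconstant geodesic loops. So the curvature
bound holds at $q_N$ for large $N$. By smooth convergence, nonconstant
geodesic loops at $q_N$ of length at most $2\pi$ would have lengths
bounded away from zero, and would subconverge to a nonconstant geodesic
loop of the limit. This contradiction proves the claim.

\smallskip
By \eqref{eq:kling}, $\inj(g_N)\ge r_\delta$ for large $N$. The nodal
disc embeds in $V_1$, so $\tau(g_N)\le t_0<\pi/2+3\delta$. It remains
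to take $\delta$ small.
\end{proof}

\begin{remark}
For these metrics all three quantities in the display of Theorem
\ref{th:ekm}, with $K=1+\epsilon$, tend to $\pi/2$ as $\epsilon\to0$.
So on no closed overtwisted contact 3-manifold can either lower bound
be improved by a constant factor.
\end{remark}


\section{Injectivity and tight geodesic balls}

We now show that the failure in Theorem \ref{th:global} is limited to a
bounded factor. Becker \cite{Becker} proved that a contact 3-manifold
whose Reeb flow is free and proper is universally tight. The argument
below is a local version of this. Although the Reeb flow on $M$ may be
recurrent, a gap in its return times to a small set lets us discard the
late returns.

\begin{theorem}\label{th:darboux}
Let $g$ be a complete metric compatible with $\xi=\ker\alpha$, where
$|\alpha|=1$. Let $L>0$, and let $U\subset M$ be an open set such that
\[
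 \inj_x\ge L\quad\text{and}\quad d(x,y)<\tfrac23L\qquad
 \text{for all }x,y\in U .
\]
Then $U$ is tight. If $U$ is simply connected, there is an embedding
$F:U\to\real^3$ with $F^*(dZ+X\,dY)=\alpha$. In particular,
\[
 \tau(g)\ge\tfrac13\inj(g).
\]
\end{theorem}

\begin{proof}
Let $\Phi_s$ be the Reeb flow, and let $x\in U$. Reeb orbits are unit
speed geodesics, so $d(x,\Phi_sx)=|s|$ for $|s|\le L$. For
$L\le|s|\le\frac43L$ the triangle inequality gives
$d(x,\Phi_sx)\ge2L-|s|\ge\frac23L$. Consequently,
\begin{equation}\label{eq:gap}
 x\in U,\ \ \Phi_sx\in U,\ \ |s|\le\tfrac43L
 \quad\Longrightarrow\quad |s|=d(x,\Phi_sx)<\tfrac23L .
\end{equation}

For $x,y\in U$ write $x\sim y$ if $y=\Phi_sx$ with $|s|<\frac23L$. By
\eqref{eq:gap} this $s$ is unique, the relation is transitive, and its
graph is closed in $U\times U$. The quotient map
$\Pi:U\to\Sigma=U/\!\sim$ is open, since the saturation of an open set
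is open. Hence $\Sigma$ is Hausdorff and second countable.

Let $D\subset U$ be a small open disc transverse to $R$. By
\eqref{eq:gap}, two equivalent points of $D$ are joined by a Reeb arc
of length at most $\operatorname{diam}D$. Such an arc stays in a flow
box, so the two points coincide. Thus $\Pi$ maps $D$ homeomorphically
onto an open subset of $\Sigma$. The transition maps between such discs
are holonomy maps of the flow, and so are smooth. This makes $\Sigma$ a
smooth surface and $\Pi$ a submersion.

Cover $\Sigma$ by the images of such discs $D_i$. Each
$y\in\Pi^{-1}(\Pi D_i)$ is uniquely of the form $\Phi_{s_i(y)}x$ with
$x\in D_i$ and $|s_i(y)|<\frac23L$. The pair $(x,s_i)$ is a system of
coordinates, in which $\alpha=ds_i+\alpha|_{D_i}$. By \eqref{eq:gap},
the differences $s_i-s_j$ are constant on equivalence classes. Take a
partition of unity $\{\chi_i\}$ on $\Sigma$ subordinate to the cover,
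and put $\bar s=\sum_i(\chi_i\circ\Pi)\,s_i$. Each $\bar s-s_i$
descends to $\Pi D_i$. Therefore
\[
 (\Pi,\bar s):U\to\Sigma\times\real
\]
is an open embedding, and $\alpha=d\bar s+\Pi^*\sigma$ for a 1-form
$\sigma$ on $\Sigma$. The contact condition says that $d\sigma$ is an
area form. By Stokes' theorem no component of $\Sigma$ is closed, so
the universal cover of each component is a plane.

On such a plane write $d\sigma=\varrho\,dx_1\wedge dx_2$ with
$\varrho>0$. Put
\[
 X=\int_0^{x_1}\varrho(r,x_2)\,dr,\qquad Y=x_2 .
\]
Then $(X,Y)$ is an embedding of the plane into $\real^2$, and
$\sigma=X\,dY+dk$ for some function $k$. With $Z=\bar s+k$ we obtain
$d\bar s+\sigma=dZ+X\,dY$. So the universal cover of each component of
$\Sigma\times\real$ embeds in the standard $\real^3$, preserving the
contact form.

An overtwisted disc in $U$ would lift to such a cover, contradicting
Bennequin's theorem. If $U$ is simply connected, then $U$ itself lifts,
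which gives $F$. For the last claim take $U=B_p(L/3)$, where
$0<L\le\inj(g)$ is finite.
\end{proof}

\begin{remark}
The proof uses compatibility only to know that Reeb orbits are unit
speed geodesics. The bound on the injectivity radius is needed only at
points of $U$. Theorem \ref{th:pointed} shows that a bound at one point
is not enough.
\end{remark}

By Theorems \ref{th:global} and \ref{th:darboux}, the infimum of
$\tau(g)/\inj(g)$ over the compatible metrics on a closed contact
3-manifold equals $1$ if the structure is tight, and lies in
$[\frac13,\frac12]$ if it is overtwisted. We have not determined its
exact value in the second case. By Theorem \ref{th:ekm}, a ratio below
$\frac12$ would require $\conv(g)<\frac12\inj(g)$.

\begin{question}
Does every complete compatible metric on a contact 3-manifold satisfy
$\tau(g)\ge\frac12\inj(g)$?
\end{question}

\end{document}
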